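\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\f}{\varphi}
\let\leq=\leqslant
\let\geq=\geqslant
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial identities, products, and derived length]{Derived length for automorphisms with a polynomial identity and for products of two nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(x)\in\Z[x]$ have degree $d$ and no root of unity other than $1$ among its roots. Let $G$ be a finite group whose order avoids a finite set of primes depending on $f(x)$, and let $\f$ be an automorphism of $G$, not necessarily coprime, that satisfies the identity $f(x)$ and fixes $m$ elements. We prove that $G$ has a nilpotent normal subgroup of $(d,m)$-bounded index and derived length $O(d\log d)$. If $m=1$, then $G$ is nilpotent of derived length at most $d$.

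The proof exploits a factorization into two nilpotent parts. We also show that such a factorization alone gives no bound: there are finite $2$-groups of arbitrarily large derived length that are products of an abelian group and a group of class $2$. This gives a negative answer to the derived length problem for products of two nilpotent groups (Kourovka Notebook, Problem 14.53's neighbour 14.43).
\end{abstract}

\maketitle

\section{Introduction}

We are interested in the derived length of a finite group $G$ with an automorphism $\f$ that has few fixed points and satisfies a polynomial identity. Following Moens \cite{moe}, we call $f(x)=a_0+a_1x+\cdots+a_dx^d\in\Z[x]$ an ordered identity of $\f$ if
$$g^{a_0}\cdot\f(g)^{a_1}\cdots\f^d(g)^{a_d}=1\qquad\text{for all }g\in G.$$
Throughout, we write $m:=|C_G(\f)|$.

The classical case is $f(x)=-1+x^d$. Here Hartley \cite{har} bounded the index of the soluble radical in terms of $d$ and $m$. Khukhro \cite{khu25} recently bounded its Fitting height, with no assumption of coprimeness. If $d$ is prime and $m=1$, then $G$ is nilpotent of $d$-bounded class by the theorems of Thompson \cite{tho} and Higman \cite{hig}. Kreknin and Kostrikin \cite{kre,kre-kos} made the bound explicit, and it is doubly exponential in $d$. For prime $d$ and arbitrary $m$, Khukhro \cite{khu90} obtained a nilpotent subgroup of $(d,m)$-bounded index and $d$-bounded class. \\

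Less is known for other polynomials. For primitive $f(x)$, the Fitting height is $d$-bounded if $m=1$ \cite{khu-moe}. If instead $\f$ is coprime, then the soluble radical has $(d,m)$-bounded index and Fitting height \cite{moe}. Neither result says anything about the nilpotent layers. Nilpotency theorems have been obtained for $m=1$ and irreducible $f(x)$, away from finitely many primes, with class at most $d^{2^d}$; see \cite{bur-moe} and the introduction of \cite{moe}. They rest on the theory of graded Lie rings with $d$ non-zero components, where the Kreknin--Shalev bound \cite{kre,sha} on the derived length is exponential in $d$.

For almost all polynomials and almost all primes, we allow arbitrary $m$ and arbitrary $|\f|$, we replace bounded Fitting height by nilpotency, and we obtain a nearly linear bound on the derived length that does not involve $m$.

\begin{theorem*}
Let $f(x)\in\Z[x]$ have degree $d\geq1$ and no root of unity other than $1$ among its roots. There is a finite set of primes $\sigma(f)$ with the following property. Let $G$ be a finite $\sigma(f)'$-group with an automorphism that satisfies the identity $f(x)$ and fixes $m$ elements.
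\begin{enumerate}
\item[\rm (a)] $G$ has a nilpotent normal subgroup of $(d,m)$-bounded index, of class less than $(d^2+1)^d$, and of derived length at most $\lceil d\log_2(d^2+1)\rceil$.
\item[\rm (b)] If $m=1$, then $G$ is nilpotent of class less than $2^d$ and of derived length at most $d$.
\end{enumerate}
\end{theorem*}

The set $\sigma(f)$ is given in Definition \ref{d-sigma}. We only use the identity on abelian sections, and in that generality the derived length can exceed $\sqrt{2d}-2$ (Example \ref{ex-lower}). Some condition on the roots is necessary (Example \ref{ex-first}). Our method does not reach the primes in $\sigma(f)$, nor polynomials with other cyclotomic factors. In particular, it does not bound the derived length for $f(x)=-1+x^d$. \\

Behind part (b) is a decomposition of a Lie algebra into the sum of two nilpotent subalgebras, its positive part and its negative part. One may ask whether such a factorization is already enough to bound the derived length. For groups, this is an old problem. A product of two abelian groups is metabelian by It\^o's theorem \cite{ito}, and a finite product of two nilpotent groups is soluble by the theorem of Wielandt and Kegel \cite{wie,keg}. Cossey and Stonehewer \cite{cos-sto} showed that the derived length can exceed the sum of the two classes. Problem 14.43 of the Kourovka Notebook \cite{kour} asks for a bound in terms of these classes. It is also asked whether an arbitrary product of two nilpotent groups is soluble; see \cite{afg}. We answer both questions in the negative, already for the smallest pair of classes that It\^o's theorem permits.

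\begin{theorem}\label{t-product}
For every $k$ there is a finite $2$-group $G=AB$ of derived length greater than $k$ in which $A$ is elementary abelian, $B$ is nilpotent of class at most $2$, and $A\cap B=1$. There is also an insoluble, locally finite $2$-group with such a factorization.
\end{theorem}

The Lie algebra used in the proof is due to Petravchuk \cite{pet}. We are not aware that its consequence for groups has been drawn before. We make no claim for odd primes. \\

The paper is organized as follows. In Section \ref{s-graded} we treat $\Z$-graded Lie algebras, by removing one extreme component of a module at a time. We pass to $p$-groups in Section \ref{s-nilpotent}, and we bound the index of the Fitting subgroup in Section \ref{s-soluble}. The main theorem is proved in Section \ref{s-main}. Section \ref{s-product}, which can be read independently, contains the proof of Theorem \ref{t-product}.

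\section{Definitions and examples}

\begin{definition}\label{d-ann}
Let $\f$ be an automorphism of a group $G$. We say that $f(x)\in\Z[x]$ \emph{annihilates} $\f$ if $f(\f)=0$ on every $\f$-invariant abelian section of $G$. The \emph{eigenvalues} of $\f$ are its eigenvalues in $\overline{\F}_p$ on the $\f$-invariant elementary abelian $p$-sections of $G$, for all primes $p$.
\end{definition}

Every identity of $\f$ in the sense of \cite{moe}, ordered or not, annihilates $\f$. The property clearly passes to $\f$-invariant sections. For finite soluble $G$, the Jordan--H\"older theorem shows that all eigenvalues occur on the factors of any one $\f$-invariant series with elementary abelian factors. We also recall that $\f$ has at most $|C_G(\f)|$ fixed points on each $\f$-invariant section of a finite group $G$; see \cite[Lemma 2.1]{khu25}.

\begin{definition}\label{d-sigma}
Let $f(x)$ be as in the main theorem. Write $f(x)=(x-1)^e g(x)$, where no root of $g(x)$ is a root of unity, and put $N:=3^d\cdot(2d)!$. We let $\sigma(f)$ be the set of prime divisors of the non-zero integer
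$$2\cdot\prod_{j=1}^{N}\ \prod_{\zeta^j=1}g(\zeta).$$
\end{definition}

\begin{remark}\label{r-sigma}
Let $p\notin\sigma(f)$. Then $p\nmid g(1)$, so that $f(x)$ is non-zero modulo $p$. Every root of $f(x)$ in $\overline{\F}_p^{\times}$ other than $1$ has multiplicative order greater than $N$. A finite $\sigma(f)'$-group has odd order, and so it is soluble \cite{fei-tho}.
\end{remark}

\begin{example}\label{ex-first}
\begin{enumerate}
\item[\rm (a)] Let $p\geq5$. An extraspecial group of exponent $p$ has an automorphism of order prime to $p$ with eigenvalues $2$ and $1/2$ on the Frattini quotient and $1$ on the centre. It is annihilated by $(x-1)(x-2)(2x-1)$ and it fixes $p$ elements. As the group grows, the fixed points come to lie in every subgroup of a given index. So the case $m>1$ cannot be reduced to the case $m=1$ by passing to a subgroup.
\item[\rm (b)] Let $r$ and $q$ be odd primes with $q\equiv1\bmod r$, and let $\zeta\in\F_q^\times$ have order $r$. The matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ induces a fixed-point-free automorphism of order $4$ on $\F_q^2\rtimes\langle\operatorname{diag}(\zeta,\zeta^{-1})\rangle$. The Fitting subgroup has index $r$. So the main theorem fails for $f(x)=-1+x^4$.
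\end{enumerate}
\end{example}

\section{The graded case}\label{s-graded}

In this section, $L=\bigoplus_{a\in\Z}L_a$ is a graded Lie algebra over a field. We put $L_-:=\bigoplus_{a<0}L_a$ and $L_{\geq0}:=\bigoplus_{a\geq0}L_a$. Modules are graded right modules, and $U(L)$ is the universal enveloping algebra. If a module $V\neq0$ has finitely many non-zero components, then its \emph{top component} is the non-zero $V_b$ with $b$ maximal. For a subspace $X\subseteq L$, we write $X^r$ for the span in $U(L)$ of the products of $r$ elements of $X$.

The recursion in the first lemma resembles the one in Kegel's theorem on sums of two nilpotent associative rings \cite{keg63}.

\begin{lemma}\label{l-top}
Let $d,r\geq1$. Suppose that $V_bL_0^r=0$ whenever $V_b$ is the top component of a module $V$ with at most $d$ non-zero components. Then every module $V$ with at most $k\leq d$ non-zero components satisfies $VL^{T_k}=0$, where $T_k:=(r+1)^k-1$.
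\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ we have $V=0$. So let $V_b$ be the top component of $V$, and put
$$Y_j:=V_bL_0^j\qquad\text{and}\qquad V^j:=Y_jU(L_-)\qquad(0\leq j\leq r).$$
We have $Y_{j+1}\subseteq Y_j$ and $Y_r=0$. Since $V_bL_a=0$ for $a>0$, we also have $Y_jL_{\geq0}\subseteq Y_{j+1}$. The Poincar\'e--Birkhoff--Witt theorem gives $U(L)=U(L_{\geq0})U(L_-)$, so that $V^j=Y_jU(L)$ is a submodule.

The same theorem shows that the augmentation ideal of $U(L)$ is $J=L_{\geq0}U(L)+L_-U(L_-)$. Hence the submodule $W^j:=V^{j+1}+Y_jJ$ satisfies
$$W^j=V^{j+1}+Y_jL_-U(L_-).$$
So $W^j/V^{j+1}$ has no component in degree $b$. Neither has $V/V^0$, and $L$ acts trivially on $V^j/W^j$. The series
$$V\supseteq V^0\supseteq W^0\supseteq V^1\supseteq\cdots\supseteq W^{r-1}\supseteq V^r=0$$
therefore has $r$ trivial factors and $r+1$ factors with at most $k-1$ non-zero components. By induction, $V$ is annihilated by every product of $r+(r+1)T_{k-1}=T_k$ elements of $L$.
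\end{proof}

Taking $r=1$ and the adjoint module, we obtain the following.

\begin{corollary}\label{c-graded}
If $L_0=0$ and $L$ has at most $d$ non-zero components, then $L$ is nilpotent of class less than $2^d$.
\end{corollary}

We now allow $L_0$ to have finite dimension. The existence of a nilpotent ideal of bounded codimension and $d$-bounded class is a theorem of Khukhro, Makarenko, and Shumyatsky \cite{kms}. We need a different statement, with a much smaller class. The idea of representing elements of $L_0$ by mutually independent commutators goes back to Khukhro \cite{khu90}.

\begin{definition}\label{d-b12}
We put $B_1(d):=(d^2+1)^d-1$ and $B_2(d,\mu):=\mu+2^{\mu+1}d^2\mu^3$.
\end{definition}

\begin{proposition}\label{p-graded}
Let $L$ have at most $d$ non-zero components and let $\dim L_0\leq\mu$, where $\mu\geq1$. Then $L$ has a subspace $D$ of codimension at most $B_2(d,\mu)$ with the following property. If $L_0$ lies in the subalgebra generated by $D$, then $L$ is nilpotent of class at most $B_1(d)$.
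\end{proposition}

\begin{proof}
Put $R:=d\mu^2$ and fix $a>0$. We define the \emph{rank} of $\lambda\in L_0^*$ to be the rank of the bilinear form $(x,y)\mapsto\lambda([x,y])$ on $L_a\times L_{-a}$. Let $S(t)$ be the span of the functionals of rank at most $t$. The chain $S(2R)\subseteq S(4R)\subseteq\cdots$ lies in a space of dimension at most $\mu$. So there is some $t$ with $2R\leq t\leq2^{\mu+1}R$ and $S(t)=S(2t)$. Let $Z_a\subseteq L_0$ be the annihilator of $S(t)$. It has four properties.

\smallskip
(i) \emph{$Z_a$ is an ideal of $L_0$.} For $z\in L_0$ we have
$$\lambda([z,[x,y]])=\lambda([[z,x],y])+\lambda([x,[z,y]]).$$
So the rank of $\lambda\circ\operatorname{ad}z$ is at most twice that of $\lambda$. Since $S(t)=S(2t)$, this space is invariant under $L_0$, and then so is $Z_a$.

\smallskip
(ii) \emph{The subspaces $D_{\pm a}:=\{x\in L_{\pm a}\mid[x,L_{\mp a}]\subseteq Z_a\}$ have codimension at most $\mu t$ in $L_{\pm a}$.} Indeed, $S(t)$ is spanned by at most $\mu$ functionals of rank at most $t$.

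\smallskip
(iii) \emph{If $X\subseteq L_a$ and $Y\subseteq L_{-a}$ are subspaces of codimension at most $R$, then $Z_a\subseteq[X,Y]$.} A functional vanishing on $[X,Y]$ has rank at most $2R\leq t$, and so it vanishes on $Z_a$.

\smallskip
(iv) \emph{If $V_b$ is the top component of a module with at most $d$ non-zero components, then $V_bZ_a^d=0$.} Let $z_1,\ldots,z_d\in Z_a$. We choose, for $i=1,\ldots,d$ in turn, expressions
$$z_i=\sum_{j=1}^{\mu}[x_{ij},y_{ij}]\qquad(x_{ij}\in L_a,\ y_{ij}\in L_{-a})$$
such that $[x_{ij},y_{i'j'}]=0$ whenever $i\neq i'$. At step $i$, this imposes at most $(i-1)\mu\cdot\mu\leq R$ linear conditions on the $x_{ij}$, and as many on the $y_{ij}$. So the choice is possible by (iii); we need only $\mu$ summands because $\dim L_0\leq\mu$.

For $v\in V_b$, $x\in L_a$, and $y\in L_{-a}$, we have $vx=0$ and hence $v[x,y]=-vyx\in V_b$. So, up to sign, $vz_1\cdots z_d$ is a sum of terms
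$$v\,y_1x_1\,y_2x_2\cdots y_dx_d=v\,y_1y_2\cdots y_d\,x_1x_2\cdots x_d,$$
where $x_i$ commutes with $y_{i'}$ for $i\neq i'$. Each such term is zero, since one of the $d+1$ components $V_b,V_{b-a},\ldots,V_{b-da}$ is zero. This proves (iv).

\smallskip
We now let $D:=\bigoplus_{a\neq0}D_a$. By (ii), its codimension is at most $\mu+d\mu\cdot2^{\mu+1}R=B_2(d,\mu)$. Suppose that $L_0$ lies in the subalgebra generated by $D$. Then $L_0$ is spanned by left-normed commutators of length at least $2$ in homogeneous elements of $D$. Looking at the last entry, we see that $L_0=\sum_{a>0}Z_a$.

If $L_a=0$, then every functional has rank $0$ and $Z_a=0$. So at most $d$ of the $Z_a$ are non-zero, and a product of $d^2$ elements of their union has at least $d$ factors in one $Z_a$. By (i) we have $Z_aU(L_0)=U(L_0)Z_a$, so this product lies in $Z_a^dU(L_0)$. By (iv), the hypothesis of Lemma \ref{l-top} holds with $r=d^2$. We apply that lemma to the adjoint module.
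\end{proof}

\section{The nilpotent case}\label{s-nilpotent}

We first convert eigenvalues of large order into integers.

\begin{lemma}\label{l-integers}
Let $\Lambda$ be a set of at most $d$ elements of an abelian group, written multiplicatively. Suppose that each element of $\Lambda\setminus\{1\}$ has order greater than $3^d$. Then there is a map $\chi:\Lambda\to\Z$ such that $\chi(\lambda)=0$ exactly when $\lambda=1$, and such that $\chi(\lambda\nu)=\chi(\lambda)+\chi(\nu)$ whenever $\lambda,\nu,\lambda\nu\in\Lambda$.
\end{lemma}

\begin{proof}
Let $A$ be the abelian group with generators $e_\lambda$ for $\lambda\in\Lambda$ and relations $e_\lambda+e_\nu=e_{\lambda\nu}$ for $\lambda,\nu,\lambda\nu\in\Lambda$. In each row of the relation matrix, the absolute values sum to at most $3$. So every minor has absolute value at most $3^d$, and the torsion subgroup of $A$ has order at most $3^d$.

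Since $e_\lambda\mapsto\lambda$ defines a homomorphism, $e_\lambda$ has infinite order for $\lambda\neq1$. Some homomorphism $A\to\Z$ is therefore non-zero on all these $e_\lambda$. If $1\in\Lambda$, then the relation $e_1+e_1=e_1$ gives $e_1=0$.
\end{proof}

The next proof descends on the distribution of the fixed points along the lower central series, as in \cite{khu90}.

\begin{proposition}\label{p-nilpotent}
Let $P$ be a finite $p$-group with an automorphism $\alpha$ of order prime to $p$. Suppose that $\alpha$ has at most $d$ eigenvalues, and that those other than $1$ have order greater than $3^d$. Let $|C_P(\alpha)|=p^\mu$.
\begin{enumerate}
\item[\rm (a)] If $\mu=0$, then $P$ has class less than $2^d$.
\item[\rm (b)] In general, $P$ has a subgroup of class at most $B_1(d)$ and of index at most $p^{\,\mu E(B_1(d)+1)}$, where $E:=d\cdot d!\cdot B_2(d,\mu)$.
\end{enumerate}
\end{proposition}

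\begin{proof}
Put $c:=B_1(d)$ and $C:=C_P(\alpha)$. The set $\Lambda$ of eigenvalues is invariant under the Frobenius map, so it lies in the field $K$ of order $p^{d!}$. Let $\chi:\Lambda\to\Z$ be the map of Lemma \ref{l-integers}.

Let $Q$ be an $\alpha$-invariant subgroup of $P$. Put $Q_i:=\gamma_i(Q)/\gamma_i(Q)^p\gamma_{i+1}(Q)$ and consider the usual Lie algebra
$$L:=(Q_1\oplus\cdots\oplus Q_{c+1})\otimes_{\F_p}K,$$
in which brackets of total weight greater than $c+1$ are zero. It is generated by $Q_1$. If $L$ has class at most $n\leq c$, then $Q_{n+1}=0$, and so $\gamma_{n+1}(Q)=1$.

The automorphism $\alpha$ is diagonalizable on $L$. We let $L_a$ be the sum of the eigenspaces for the $\lambda\in\Lambda$ with $\chi(\lambda)=a$. This is a $\Z$-grading with at most $d$ non-zero components, and $L_0=C_L(\alpha)$. Since the action is coprime, $L_0$ is spanned by the images of the groups $C\cap\gamma_i(Q)$ in the $Q_i$. In particular, $\dim L_0\leq\mu$.

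If $\mu=0$, we take $Q=P$. Then Corollary \ref{c-graded} gives (a), and (b) follows since $2^d-1\leq c$.

So let $\mu\geq1$, and let $D\subseteq L$ be the subspace of Proposition \ref{p-graded}. We put
$$W:=\{w\in Q_1\mid\alpha^j(w)\otimes1\in D\text{ for }0\leq j<d\}.$$
This subspace has codimension at most $E$ in $Q_1$. It is $\alpha$-invariant because the minimal polynomial of $\alpha$ on $Q_1$ has degree at most $d$. Its inverse image $Q^*$ in $Q$ is thus an $\alpha$-invariant subgroup of index at most $p^E$. We compare the two groups by means of
$$n(Q):=\sum_{i=1}^{c+1}\log_p|C\cap\gamma_i(Q)|.$$
Clearly $n(Q^*)\leq n(Q)\leq\mu(c+1)$.

Suppose that $n(Q^*)=n(Q)$. Then $C\cap\gamma_i(Q)\subseteq\gamma_i(Q^*)$ for all $i\leq c+1$. The image of $\gamma_i(Q^*)$ in $Q_i$ is spanned by the commutators of $i$ elements of $W$. So $L_0$ lies in the subalgebra generated by $W\otimes1\subseteq D$. By Proposition \ref{p-graded}, the algebra $L$ has class at most $c$, and then so has $Q$.

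Along the chain $P\supseteq P^*\supseteq P^{**}\supseteq\cdots$, the integer $n$ can decrease at most $\mu(c+1)$ times. The first term at which it does not decrease is the required subgroup.
\end{proof}

\section{The soluble case}\label{s-soluble}

In this section, $f(x)=(x-1)^eg(x)$ is as in Definition \ref{d-sigma}. We let $G$ be a finite $\sigma(f)'$-group with an automorphism $\f$ that is annihilated by $f(x)$ and fixes at most $m$ elements. We write $F_j(G)$ for the terms of the Fitting series, with $F(G)=F_1(G)$.

\begin{definition}\label{d-b3}
We put $B_3(d,m):=(m^{2d})!$.
\end{definition}

\begin{lemma}\label{l-unipotent}
If $\f$ has no eigenvalue other than $1$, then $|G|\leq B_3(d,m)$.
\end{lemma}

\begin{proof}
Let $A$ be a $\f$-invariant abelian section. On each elementary abelian $\f$-invariant section of $A$, the only eigenvalue of $g(\f)$ is $g(1)\neq0$. So $g(\f)$ is invertible on $A$, and therefore $(\f-1)^e=0$ on $A$. The kernel of $\f-1$ has order at most $m$, so that $|A|\leq m^e\leq m^d$.

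Let $B$ be a maximal $\f$-invariant normal subgroup of $G$ of class at most $2$. Then $|B|\leq m^{2d}$. Suppose that $C_G(B)\neq Z(B)$. Since $G$ is soluble, there is a $\f$-invariant normal subgroup $M$ of $G$ with $Z(B)<M\leq C_G(B)$ and $M/Z(B)$ abelian. Then $MB$ has class at most $2$, contrary to maximality. So $G/Z(B)$ embeds in $\operatorname{Aut}(B)$, and $|G|\leq|B|\cdot(|B|-1)!\leq B_3(d,m)$.
\end{proof}

We will use the following form of the Hall--Higman theorems.

\begin{lemma}\label{l-hh}
Let $q,r,t$ be primes with $q\neq r\neq t$. Let a cyclic $t$-group $\langle\psi\rangle$ act on an $r$-group $R$, inducing an automorphism of order $t^k>1$. Let $V$ be an $\F_q[R\rtimes\langle\psi\rangle]$-module on which $R$ acts faithfully. Then the minimal polynomial of $\psi$ on $V$ has degree at least $t^k-t^{k-1}$.
\end{lemma}

\begin{proof}
For $q\neq t$, this is \cite[Lemma 3.3(a)]{khu-moe}. For $q=t$, we replace $V$ by the direct sum of its composition factors. This does not increase the degree, and $R$ still acts faithfully. The resulting soluble linear group has no non-trivial normal $t$-subgroup, and the image of $\psi$ has order $t^l\geq t^k$. By \cite[Theorem B]{ha-hi}, its minimal polynomial has degree at least $t^l-t^{l-1}$.
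\end{proof}

The next argument is adapted from \cite[Proposition 4.1]{khu-moe}, but it does not require invariant Hall subgroups.

\begin{proposition}\label{p-soluble}
We have $|G:F(G)|\leq B_3(d,m)$.
\end{proposition}

\begin{proof}
By Lemma \ref{l-unipotent}, it suffices to show that $\f$ has no eigenvalue $\lambda\neq1$ on $G/F(G)$. Such an eigenvalue would occur on some $F_{j+1}(G)/F_j(G)$ with $j\geq1$. After passing to $G/F_{j-1}(G)$, we may assume that it occurs on the Sylow $r$-subgroup $R$ of $F_2(G)/F(G)$, for some prime $r$.

By Remark \ref{r-sigma}, the order of $\lambda$ exceeds $(2d)!$. It is therefore divisible by a prime power $t^k>2d$, and $t\neq r$. Let $\psi$ generate the Sylow $t$-subgroup of $\langle\f\rangle$. Then $\psi^{t^{k-1}}$ acts non-trivially on $R$.

By Gasch\"utz's theorem \cite[III.4.2, III.4.5]{hup}, the group $F(G)/\Phi(G)=\bigoplus_qV_q$ is a faithful, completely reducible module for $G/F(G)$, where $V_q$ is an elementary abelian $q$-group. The normal $r$-subgroup $R$ centralizes $V_r$, so it acts faithfully on $\bigoplus_{q\neq r}V_q$. Hence $\psi^{t^{k-1}}$ acts non-trivially on $R/C_R(V_q)$ for some $q\neq r$.

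By Lemma \ref{l-hh}, the minimal polynomial of $\psi$ on $V_q$ has degree at least $t^k/2>d$. But $\psi$ is a power of $\f$, and the algebra generated by $\f$ on $V_q$ has dimension at most $d$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{s-main}

We prove the theorem under the weaker hypothesis of Definition \ref{d-ann}.

\begin{theorem}
Let $f(x)$ be as in the main theorem. Let $G$ be a finite $\sigma(f)'$-group with an automorphism $\f$ that is annihilated by $f(x)$ and fixes $m$ elements. Then conclusions {\rm (a)} and {\rm (b)} of the main theorem hold.
\end{theorem}

\begin{proof}
By Proposition \ref{p-soluble}, the subgroup $F(G)$ has index at most $B_3(d,m)$. Let $P$ be its Sylow $p$-subgroup, and let $\alpha$ be the $p'$-part of $\f|_P$. Then $\alpha$ has the same eigenvalues as $\f|_P$. By Remark \ref{r-sigma}, Proposition \ref{p-nilpotent} applies to $P$ and $\alpha$.

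On $C_P(\alpha)$, the automorphism $\f$ has $p$-power order. So $|C_P(\alpha)|\leq B_3(d,m)$ by Lemma \ref{l-unipotent}. Moreover, if $C_P(\alpha)\neq1$, then $C_P(\f)\neq1$ and $p$ divides $m$. So $P$ has class less than $2^d$ when $p\nmid m$. When $p\mid m$, it has a subgroup of $(d,m)$-bounded index and class at most $B_1(d)$.

The product of these groups has $(d,m)$-bounded index in $G$ and class at most $B_1(d)$, and the same is then true of its normal core. If $m=1$, then $B_3(d,m)=1$, so that $G=F(G)$ has class less than $2^d$. The bounds on the derived length follow from the inclusion $H^{(j)}\leq\gamma_{2^j}(H)$, valid in every group $H$.
\end{proof}

In this theorem, the derived length cannot be bounded by less than about $\sqrt{2d}$, and the class cannot be bounded by a polynomial in $d$.

\begin{example}\label{ex-lower}
Fix $\ell\geq1$. Let $f(x)\in\Z[x]$ have the simple roots $2^w$, where $-\ell(\ell+1)/2\leq w\leq\ell$ and $w\neq0$, and no other roots. Its degree is $d=\ell(\ell+3)/2$, so that $\ell>\sqrt{2d}-2$. Let $p>2^\ell$ be a prime outside $\sigma(f)$.

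Consider the exterior algebra over $\F_p$ on $y_1,\ldots,y_\ell$. Let $\mathfrak g$ be the Lie superalgebra spanned by its superderivations $y_I\partial_j$ with $I\subseteq\{1,\ldots,j-1\}$. We give $\partial_j$ the weight $\ell+1-j$ and $y_j$ the opposite weight. The weight of $y_I\partial_j$ is positive for $I=\varnothing$ and negative otherwise, and it lies in the range above.

We have $[\partial_k,y_ky_I\partial_j]=y_I\partial_j$ for $k<j$ and $I\subseteq\{k+1,\ldots,j-1\}$. By induction on $k$, each such $y_I\partial_j$ is a $k$-fold derived commutator of $2^k$ basis elements. In particular, this holds for $\partial_\ell$ with $k=\ell-1$.

Let $\mathcal E$ be the augmentation ideal of the exterior algebra on $2^\ell$ new generators. The Grassmann envelope $(\mathfrak g_{\bar0}\otimes\mathcal E_{\bar0})\oplus(\mathfrak g_{\bar1}\otimes\mathcal E_{\bar1})$ is a Lie algebra of class less than $p$. Tensoring the $2^{\ell-1}$ basis elements with disjoint monomials of degree $1$ or $2$ shows that its derived length is at least $\ell$. Multiplication by $2^w$ in weight $w$ is an automorphism of it. The Lazard correspondence now gives a $p$-group of derived length at least $\ell$ with a fixed-point-free automorphism annihilated by $f(x)$.
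\end{example}

\section{Products of two nilpotent groups}\label{s-product}

In Corollary \ref{c-graded}, the algebra is the sum of two nilpotent subalgebras, and each of them acts nilpotently on the whole algebra. We now see what happens without the second property. We use Petravchuk's example \cite{pet}, written in terms of the matrix units $E_{ij}$ of $M_3(\F_2)$. Put
$$e:=E_{12}+E_{23},\quad f:=E_{21}+E_{32},\quad h:=E_{11}+E_{33},\quad u:=E_{13},\quad v:=E_{31}.$$

\begin{lemma}\label{l-petravchuk}
The span $\mathfrak l$ of $e,f,h,u,v$ is a Lie algebra. It is the direct sum, as a vector space, of an abelian subalgebra $\mathfrak a$ and a subalgebra $\mathfrak b$ of class $2$. Each of $e,f,h$ is the bracket of two elements of $\{e,f,h\}$.
\end{lemma}

\begin{proof}
Multiplying the matrices, we find
\begin{gather*}
[e,f]=h,\quad[h,e]=e,\quad[h,f]=f,\quad[u,v]=h,\quad[e,v]=f,\quad[f,u]=e,\\
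[h,u]=[h,v]=[e,u]=[f,v]=0.
\end{gather*}
So $\mathfrak l$ is a Lie algebra, and $\mathfrak b:=\langle u,v,h\rangle$ is a subalgebra of class $2$. The elements $e+v$ and $f+u$ are the permutation matrices of the two $3$-cycles. They commute, and they span a complement $\mathfrak a$ to $\mathfrak b$.
\end{proof}

We turn Lie algebras into groups by adjoining commuting variables of square zero. This is a familiar device in work on Engel and Burnside problems; cf. \cite{zel}. The point here is that it preserves factorizations.

\begin{definition}
Let $R_n:=\F_2[t_1,\ldots,t_n]/(t_1^2,\ldots,t_n^2)$. For a non-empty subset $I\subseteq\{1,\ldots,n\}$, put $t_I:=\prod_{i\in I}t_i$. For a subalgebra $\mathfrak k\subseteq\mathfrak l$, we let $G_n(\mathfrak k)$ be the subgroup of $\operatorname{GL}_3(R_n)$ generated by all $1+t_Ix$ with $x\in\mathfrak k$.
\end{definition}

Since $t_I^2=0$, we have
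\begin{equation}\label{eq-add}
(1+t_Ix)(1+t_Iy)=1+t_I(x+y).
\end{equation}
In particular, each generator has order at most $2$. The commutator of two generators is therefore $(1+t_Ix+t_Jy+t_It_Jxy)^2$, which gives
\begin{equation}\label{eq-comm}
[1+t_Ix,\,1+t_Jy]=1+t_It_J[x,y].
\end{equation}
Here $t_It_J=t_{I\cup J}$ if $I\cap J=\varnothing$, and $t_It_J=0$ otherwise.

\begin{lemma}\label{l-order}
We have $|G_n(\mathfrak k)|=|\mathfrak k|^{2^n-1}$. Moreover, $G_n(\mathfrak a)\cap G_n(\mathfrak b)=1$.
\end{lemma}

\begin{proof}
List the non-empty subsets as $I_1,\ldots,I_s$ in order of non-decreasing size, where $s=2^n-1$. Let $H_j$ be generated by the elements $1+t_{I_i}x$ with $i\geq j$ and $x\in\mathfrak k$, and put $H_{s+1}:=1$. By \eqref{eq-comm}, each $H_j$ is normal in $G_n(\mathfrak k)$. By \eqref{eq-add}, every element of $H_j$ has the form $(1+t_{I_j}x)g$ with $x\in\mathfrak k$ and $g\in H_{j+1}$.

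The $t_{I_i}$ with $i>j$ span an ideal of $R_n$, and $g$ is congruent to $1$ modulo this ideal. So $x$ is the coefficient of $t_{I_j}$ in $(1+t_{I_j}x)g$. It follows that $|H_j/H_{j+1}|=|\mathfrak k|$, which gives the order.

It also follows that, for $1\neq g\in G_n(\mathfrak k)$, the first non-zero coefficient of $g-1$ lies in $\mathfrak k$. As $\mathfrak a\cap\mathfrak b=0$, this gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-product}]
Let $G:=G_n(\mathfrak l)$, $A:=G_n(\mathfrak a)$, and $B:=G_n(\mathfrak b)$. By Lemma \ref{l-order}, we have $A\cap B=1$ and $|A|\cdot|B|=(4\cdot8)^{2^n-1}=|G|$. So $G$ is a finite $2$-group and $G=AB$.

By \eqref{eq-add} and \eqref{eq-comm}, the group $A$ is generated by commuting involutions. The commutator of two generators of $B$ is trivial or of the form $1+t_Ih$, and such an element is central in $B$. So $B$ has class at most $2$.

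We claim that $1+t_Ix\in G^{(j)}$ whenever $|I|=2^j$ and $x\in\{e,f,h\}$. This is clear for $j=0$. For $j>0$, we split $I$ into disjoint halves $I'$ and $I''$. By Lemma \ref{l-petravchuk}, we can write $x=[x',x'']$ with $x',x''\in\{e,f,h\}$. Then $1+t_Ix=[1+t_{I'}x',\,1+t_{I''}x'']$ by \eqref{eq-comm}, and the claim follows by induction. For $n=2^k$, we conclude that $G^{(k)}\neq1$.

Finally, the inclusions $R_n\subseteq R_{n+1}$ give ascending chains of groups. The union $\bigcup_nG_n(\mathfrak l)$ is an insoluble, locally finite $2$-group. It is the product of the elementary abelian group $\bigcup_nG_n(\mathfrak a)$ and the group $\bigcup_nG_n(\mathfrak b)$ of class $2$, and these intersect trivially.
\end{proof}

\end{document}
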